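\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amssymb,amsthm,amsmath,enumerate,cite}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Wires}{\mathcal{W}}
\newcommand{\FLip}{\mathcal{F}^{\mathrm{Lip}}_1}
\newcommand{\dist}{\operatorname{dist}}

\title{Exact Representation of Smooth Functions\\ With Networks of Univariate Lipschitz Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kolmogorov's theorem expresses every continuous function of several variables through addition and
finitely many continuous functions of one variable. In this paper, we show that for smooth targets all of
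the univariate functions can be chosen Lipschitz continuous. For each dimension $d$, we construct one
network architecture with three nonlinear layers that represents every function of class $C^{4(d+5)^2}$
exactly on the unit cube. The activation functions are Lipschitz in the first layer and continuously
differentiable in the other two, and only the middle layer depends on the target. In particular, every
analytic function is locally a finite superposition of univariate Lipschitz functions and addition.
The proof builds a sequence of catalog networks whose accuracy improves while their size and their
Lipschitz constants stay bounded.
\end{abstract}

\section{Introduction}

\IEEEPARstart{E}{very} continuous function on a cube is a finite superposition of continuous univariate
functions and addition. This theorem of Kolmogorov and Arnold \cite{Kol,Arn} settled the continuous version
of Hilbert's thirteenth problem. Its univariate functions, however, are highly irregular, and the known
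constructions do not make them Lipschitz even if the target is analytic. Here we prove that a sufficiently
smooth target always has a representation made entirely of Lipschitz functions. More precisely, every
$f\in C^{4(d+5)^2}(\R^d)$ can be written on $[0,1]^d$ as
\begin{equation}\label{eq:rep}
f(x)=c\,\Big(y_0+\sum_{\eta}\Phi_\eta\big(\eta\cdot(z,y)\big)\Big),\qquad
y=\sum_{L}G_L(L\cdot z),\qquad z=\big(x,U^1(x_1),\dots,U^d(x_d)\big).
\end{equation}
The sums run over fixed finite sets of integer vectors, and $y_0$ is one component of the vector $y$. The
$U^j$ are Lipschitz curves, the $G_L$ are $C^1$ curves, and the $\Phi_\eta$ are $C^1$ functions. Only the
$G_L$ depend on $f$.

The regularity of superpositions has been studied since the 1950s; see \cite{Vit04,Morris} for surveys.
The inner functions in Kolmogorov's formula can be taken H\"older continuous \cite{Lor,Spr}, and Fridman
\cite{Fri} made them Lipschitz; see also \cite{AK}. Fridman's theorem is the closest predecessor of ours, but
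it yields outer functions that are only continuous. In \cite{SH}, H\"older regularity is passed from the
target to the outer function, at the price of a discontinuous inner function.

Most other results are negative. Ostrowski \cite{Ost} proved that $\sum_{m\ge1}x_1^m m^{-x_2}$ is not a
superposition of analytic univariate functions and algebraic operations. Vitushkin's theorem \cite{Vit54}, in
the form given in \cite{Lor}, shows that for $r<d$ some $C^r$ functions of $d$ variables are not superpositions
of univariate Lipschitz functions and addition. So a smoothness assumption growing with $d$ cannot be
avoided. That argument compares metric entropies and says nothing about smoother targets. Vitushkin and Henkin
\cite{Vit64,VH} showed that for fixed continuous $p_i$ and fixed $C^1$ functions $u_i$ in the plane, the finite sums
$\sum_i p_i\,g_i(u_i)$ with continuous $g_i$ miss some analytic function. This was a step toward Kolmogorov's
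conjecture that some analytic function of two variables is not a superposition of univariate $C^1$ functions
and addition. We do not address that conjecture. Formula \eqref{eq:rep} shows that its Lipschitz analogue is
false, even when only the first layer is allowed to leave the class $C^1$.

The same question arises for neural networks. The irregularity of Kolmogorov's functions was a main objection
in \cite{GP}. Kolmogorov--Arnold networks \cite{KAN} were introduced in the hope that additional layers
would permit more regular functions, and their approximation theory assumes that a regular representation
exists. The obstruction for networks with many derivatives is discussed in \cite{SMS}. Recent constructions
give approximate superpositions \cite{Song} or treat targets that already have a compositional structure
\cite{Tan}. To our knowledge, it was not known at any depth whether all analytic functions of two variables
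have exact Lipschitz representations.

We use the catalog networks of Cheridito, Jentzen and Rossmannek \cite{CJR}, in which each neuron takes its own
activation function from a prescribed catalog. Their method requires approximations whose Lipschitz constants
do not depend on the accuracy, so that errors can be followed through a composition. Our approximations share this property,
but we keep the size of the network fixed and let the activation functions absorb every improvement in accuracy. The
approximations then converge to an exact representation over their Lipschitz catalog. In a way that resembles their diagonal
parallelization, we stagger the components so that one of them works while the others keep their values.

Three classical ideas also enter. Encoding a small cube by a sum of univariate functions is due to Kolmogorov
\cite{Kol}, and inserting short plateaus while keeping slopes bounded goes back to Fridman \cite{Fri}.
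We correct errors by solving linearized equations at rapidly increasing frequencies, as Nash and Moser did
\cite{Nash,Moser}. Finally, we match derivatives along a submanifold that is perturbed at each step, which is
in the spirit of holonomic approximation \cite{EM}. No theorem from these works is needed in the proofs.

Section \ref{sec:prelim} fixes the notation. Sections \ref{sec:inner} and \ref{sec:outer} construct the first
and the third layer. Section \ref{sec:main} constructs the middle layer and contains the main result,
Theorem \ref{thm:main}. Section \ref{sec:cons} draws consequences for general catalog networks, and Section
\ref{sec:concl} lists what remains open. The proofs are collected in the Appendix.

\section{Notation and Preliminary Results}\label{sec:prelim}

A \emph{catalog} is a set of continuous maps between Euclidean spaces. A \emph{catalog network} of depth $D$
\cite{CJR} realizes a composition
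$\mathcal G_D\circ\mathcal A_D\circ\dots\circ\mathcal G_1\circ\mathcal A_1$, where each $\mathcal A_l$ is affine
and each $\mathcal G_l$ applies members of the catalog to consecutive blocks of coordinates. Its \emph{width}
is the largest dimension that occurs. We work with the catalog
\[
\FLip=\{g\colon\R\to\R : g\text{ is $1$-Lipschitz and }|g(0)|\le1\}.
\]
Constants can be moved into the affine maps. Hence the scalar realizations over $\FLip$ are exactly the
finite superpositions of univariate Lipschitz functions and addition.

Fix $d\ge2$ and put
\[
b=2(d+5),\qquad R=b^2,\qquad n=56d .
\]
We write $|\cdot|$ for the maximum norm of a vector and for the order of a multi-index. The norm $\|f\|_{C^R}$
is the largest supremum norm of a derivative of order at most $R$. Starting from a large integer $q_1$, we
define the scales of \emph{level} $k\ge1$ by
\[
q_{k+1}=q_k^{\,b},\qquad \delta_k=q_k^{-1},\qquad \omega_k=q_k^{-2},\qquad h_k=q_k^{-d-4},\qquad
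\lambda_k=q_k^{\,d+5}.
\]
They satisfy
\begin{equation}\label{eq:scales}
\delta_{k+1}=\lambda_k^{-2},\qquad \lambda_{k+1}=\lambda_k^{b},\qquad \lambda_{k+2}=\lambda_k^{R},\qquad
\delta_k\Z\subseteq\omega_k\Z\subseteq\lambda_k^{-1}\Z\subseteq\delta_{k+1}\Z .
\end{equation}
The letter $C$ denotes constants that depend only on $d$, and in particular not on $q_1$ or $k$. At level $k$,
the notation $u\lesssim v$ means $u\le C^kv$. For every $C$ we have $\sup_k C^k/q_k\to0$ as $q_1\to\infty$.
We choose $q_1$ last, depending only on $d$, so that the finitely many smallness conditions below hold at all
levels.

The \emph{jet} of a function at a point $z$ consists of its derivatives of order less than $R$. We write
$u\equiv_z v$ if $u$ and $v$ have the same jet at $z$. This relation is preserved by sums, by products and by
substitution into smooth maps. Jets are measured by
\[
\|u\|_{z,\lambda}=\max_{|\alpha|<R}\lambda^{-|\alpha|}|\partial^\alpha u(z)| .
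\]

Let $c_l(u)=\cos(2\pi lu)$ for $l\ge0$ and $c_l(u)=\sin(2\pi lu)$ for $l<0$. For
$\xi\in\Xi_m=\{-R,\dots,R\}^m$ and $\theta\in\R^m$, set $c_\xi(\theta)=\prod_i c_{\xi_i}(\theta_i)$.
The first lemma says that constant phase shifts can make a sum of modulated waves vanish to high order, and
that further small shifts then generate every jet.

\begin{lemma}\label{lem:waves}
There are $\kappa\in(0,1)$ and $C_1\ge1$, depending only on $d$, with the following property. Let $m\le n$ and
$\theta_0\in\R^m$. Let $\varphi_\xi\colon\R^m\to\R$, $\xi\in\Xi_m$, be smooth functions whose derivatives of
orders $1,\dots,R-1$ at $\theta_0$ are bounded by $\kappa$.
\begin{enumerate}[\rm 1)]
\item There are $s_\xi\in[-1,1]$ with $\dist(\varphi_\xi(\theta_0)+s_\xi,\Z)\le C_1\kappa$ and
$\sum_\xi\sin\big(2\pi(\varphi_\xi+s_\xi)\big)\,c_\xi\equiv_{\theta_0}0$.
\item If $\dist(\varphi_\xi(\theta_0),\Z)\le C_1\kappa$ for all $\xi$, then the linear map sending
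$\psi\in\R^{\Xi_m}$ to the jet of $\sum_\xi\psi_\xi\cos(2\pi\varphi_\xi)\,c_\xi$ at $\theta_0$ has a linear right
inverse of norm at most $C$.
\end{enumerate}
\end{lemma}

\section{The Inner Functions}\label{sec:inner}

Let $\Wires=\{1,\dots,11\}\times\{1,\dots,5\}$. We call $(\ell,s)\in\Wires$ a \emph{wire} with \emph{label}
$\ell$, and we use the same word for the corresponding component of a curve in $\R^\Wires$. Fix an injective map
$\nu$ from the subsets of $\Wires$ to $(0,1)$.

For each $j\in\{1,\dots,d\}$, we construct curves $U_k=U_k^j\colon\R\to\R^\Wires$, starting from $U_0=0$.
Suppressing the indices $j$ and $k$ where possible, we obtain $U_k$ from $U_{k-1}$ in three steps.

\emph{Pauses.} Let $\bar U_k$ be the continuous curve that equals
$\omega\lfloor U_{k-1}(i\delta)/\omega\rfloor$ on the pause $[i\delta,i\delta+10\omega]$ for every $i\in\Z$ and is
affine between consecutive pauses. The rounding is componentwise.

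\emph{Labels.} For $i\in\{-1,\dots,q-1\}$, consider the nested intervals
\[
I_i^s=[\,i\delta+s\omega,\ (i+1)\delta+(10-s)\omega\,],\qquad s=0,\dots,5 .
\]
We attach to $i$ a label $\ell(i)$ and a set $A(i)\subseteq\Wires$. The label $\ell(i)$ is the smallest one that
\begin{enumerate}[\rm (L1)]
\item differs from $\ell(i-1)$ and $\ell(i-2)$, and
\item is not the label of a wire in any set $A(i')$ of level $k-1$ whose interval $I^3_{i'}$ meets
$[i\delta,(i+2)\delta]$.
\end{enumerate}
The set $A(i)$ consists of $(\ell(i),4)$, $(\ell(i),5)$, all wires with label $\ell(i-1)$ or $\ell(i+1)$, and the
wires of $U_{k-1}$ that are not constant on $[i\delta,(i+1)\delta]$. Indices out of range are ignored, and (L2)
is void for $k=1$.

\emph{Pulses.} For each such $i$ and $s=1,\dots,5$, add to the wire $(\ell(i),s)$ of $\bar U_k$ the continuous
trapezoidal pulse that vanishes outside $I_i^{s-1}$ and is constant on $I_i^s$. The five heights are, in this order,
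\[
(i+1)(2q)^{j-1}qh,\qquad h,\qquad h,\qquad \nu(A(i))/\lambda,\qquad 1/(2\lambda).
\]
The resulting curve is $U_k$. The first pulse encodes the position $i$. The second and third switch on the middle
layer of the network, and the last two switch on its third layer.

\begin{lemma}\label{lem:curves}
The construction is well defined, and the following hold for all $k\ge1$.
\begin{enumerate}[\rm 1)]
\item $U_k$ is $2$-Lipschitz and $|U_k-U_{k-1}|\le3\delta_k$.
\item At every point, at most one wire of $\bar U_k$ has a value outside $\omega_k\Z$. On $I_i^0$, the wires of
$\bar U_k$ with label $\ell(i)$ are constant with values in $\omega_k\Z$.
\item On $I_i^3$, the wires of $U_k$ outside $A(i)$ are constant. These include $(\ell(i),s)$ for $s\le3$.
\end{enumerate}
\end{lemma}

We set
\[
W_k(x)=\big(x,U_k^1(x_1),\dots,U_k^d(x_d)\big)\in\R^n
\]
and denote the last $55d$ coordinates of $z\in\R^n$ by $z_{j,w}$, $w\in\Wires$. By Lemma \ref{lem:curves}, the
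curves $U^j_k$ converge uniformly to $2$-Lipschitz curves $U^j$. We write $W$ for the limit of $W_k$.

A \emph{cell} of level $k$ is a tuple $Q=(i_1,\dots,i_d)\in\{-1,\dots,q_k-1\}^d$. It determines the boxes
$Q^s=\prod_jI^s_{i_j}$ and the \emph{type} $\tau(Q)=(\ell^j(i_j),A^j(i_j))_{j\le d}$. The boxes $Q^5$ cover
$[0,1]^d$. Two intervals $I_i^0$ and $I_{i'}^0$ meet only if $|i-i'|\le1$, so a point lies in at most $2^d$ boxes
$Q^0$. By (L1), the corresponding cells have distinct types.

Let $\sigma(u)=\int_0^u(v-v^2)^{R-1}dv\big/\int_0^1(v-v^2)^{R-1}dv$. This polynomial maps $[0,1]$ into itself and
satisfies $\sigma\equiv_00$ and $\sigma\equiv_11$. To a cell $Q$ we associate the polynomial
\begin{equation}\label{eq:tQ}
t_Q(z)=\prod_{j=1}^d\prod_{s=2}^3\sigma\Big(\frac{z_{j,(\ell^j(i_j),s)}-\bar z_{j,i_j,s}}{h_k}\Big),
\end{equation}
where $\bar z_{j,i,s}\in\omega_k\Z$ is the value of the wire $(\ell^j(i),s)$ of $\bar U^j_k$ on $I_i^0$. For $x\in Q^1$,
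the arguments of $\sigma$ at $W_k(x)$ lie in $[0,1]$. For $x\in Q^3$, we have $t_Q\equiv_{W_k(x)}1$.

Let $\mu=(\mu_Q)$ be a multi-index on the cells of level $k$. Put $t^\mu=\prod_Qt_Q^{\mu_Q}$ and
$X_\mu=[0,1]^d\cap\bigcap_{\mu_Q>0}Q^1$. We call $\mu$ \emph{admissible} if $1\le|\mu|\le2^dR$ and
$X_\mu\ne\emptyset$. The next lemma localizes $t^\mu$ to $X_\mu$ by ridge functions whose directions do not depend on
the level.

\begin{lemma}\label{lem:lookup}
There is a finite set $\Lambda\subset\Z^n$, depending only on $d$, such that for every level $k$ and every
admissible $\mu$ there are smooth $G_{\mu,L}\colon\R\to\R$ for which
$T_\mu(z)=\sum_{L\in\Lambda}G_{\mu,L}(L\cdot z)$ has the following properties.
\begin{enumerate}[\rm 1)]
\item $T_\mu\equiv_{W_k(x)}t^\mu$ for $x\in X_\mu$, and $T_\mu\equiv_{W_k(x)}0$ for $x\in[0,1]^d\setminus X_\mu$.
\item $T_\mu$ depends only on the coordinates $z_{j,(\ell^j(i_j),s)}$ with $s\le3$ and $\mu_{(i_1,\dots,i_d)}>0$.
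\item $\sum_\mu|G_{\mu,L}^{(m)}(u)|\le Ch_k^{-m}$ for all $u\in\R$, $L\in\Lambda$ and $0\le m\le R$.
\end{enumerate}
\end{lemma}

\section{The Outer Functions}\label{sec:outer}

The outputs of the middle layer are arranged in groups. A \emph{bank} is a pair $\beta=(p,\tau)$ consisting of a
parity $p\in\{0,1\}$ and a tuple $\tau=(\ell_j,A_j)_{j\le d}$ of labels and subsets of $\Wires$. A cell $Q$ of level
$k$ has the bank $\beta(Q)=(k\bmod2,\tau(Q))$. We consider vectors $y\in\R^M$ with one coordinate $y_0$ and one
coordinate $y_{\beta,\xi}$ for each bank $\beta$ and each $\xi\in\Xi_n$. The number $M$ depends only on $d$.

For $A\subseteq\Wires$, let $g_A(u)$ be the multiple of
$\sin^{2R}(\pi u)\prod_{A'\ne A}\sin^{2R}(\pi(u-\nu(A')))$ with $g_A(\nu(A))=1$. Define the trigonometric polynomials
\[
\Gamma_\tau(\theta)=\prod_{j=1}^dg_{A_j}(\theta_{j,(\ell_j,4)})\sin^{2R}(\pi\theta_{j,(\ell_j,5)}),\qquad
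P_p(\theta,y)=\sum_\tau\Gamma_\tau(\theta)\sum_{\xi\in\Xi_n}\sin(2\pi y_{(p,\tau),\xi})\,c_\xi(\theta),
\]
and set
\[
F_k(z,y)=y_0+\sum_{l=1}^k2^{-l}\lambda_l^{-1}P_{l\bmod2}(\lambda_lz,\lambda_ly).
\]
For every multi-index $\gamma\ne0$, there is a constant $C_\gamma$ depending only on $d$ and $\gamma$ with
\begin{equation}\label{eq:Fbound}
|\partial^\gamma F_k|\le C_\gamma\lambda_k^{|\gamma|-1}.
\end{equation}
Both $P_0$ and $P_1$ are finite sums of sinusoids $P_{p,\eta}(\eta\cdot(\theta,y))$ with $\eta\in\Z^{n+M}$. Therefore
$F_k$ converges uniformly to
\begin{equation}\label{eq:F}
F(z,y)=y_0+\sum_\eta\Phi_\eta\big(\eta\cdot(z,y)\big),\qquad
\Phi_\eta(u)=\sum_{l=1}^\infty2^{-l}\lambda_l^{-1}P_{l\bmod2,\eta}(\lambda_lu).
\end{equation}
Each $\Phi_\eta$ is bounded and has a bounded continuous derivative.

The factors $\Gamma_\tau$ ensure that a bank is read at frequency $\lambda_k$ only on its own cells.

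\begin{lemma}\label{lem:gates}
Let $x\in[0,1]^d$. Then $\Gamma_\tau(\lambda_k\,\cdot)\equiv_{W_k(x)}0$ unless $x\in Q^3$ for a cell $Q$ of level $k$
and type $\tau$. If $x\in Q^5$ for such a cell, then $\Gamma_\tau(\lambda_kW_k(x))=1$.
\end{lemma}

The following definition collects the properties of the middle layer that we maintain from level to level.

\begin{definition}\label{def:tuned}
A smooth map $S\colon\R^n\to\R^M$ is \emph{tuned at level $k$} if
\begin{enumerate}[\rm (T1)]
\item $|\partial^\alpha S|\le(1-2^{-k})\kappa\lambda_k^{|\alpha|-1}$ on $\R^n$ for $1\le|\alpha|\le R$,
\item for each bank $\beta=(p,(\ell_j,A_j)_j)$, the components $S_{\beta,\xi}$ depend only on the coordinates
$z_{j,w}$ with $w\notin A_j$, and
\item $\dist\big(\lambda_kS_{\beta(Q),\xi}(W_k(x)),\Z\big)\le C_1\kappa$ for all cells $Q$ of level $k$, all
$x\in Q^3\cap[0,1]^d$ and all $\xi$.
\end{enumerate}
\end{definition}

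For a tuned map, constant shifts of $S$ control the entire jet of $F_k(\cdot,S(\cdot))$ to first order.

\begin{lemma}\label{lem:control}
Let $S$ be tuned at level $k$, let $Q$ be a cell of level $k$, and let $z=W_k(x)$ with $x\in Q^5\cap[0,1]^d$. For
every $u\in C^R(\R^n)$, there is $\psi\in\R^M$, supported on the coordinate $0$ and the bank $\beta(Q)$, such that
\[
\partial_yF_k(\cdot,S(\cdot))\,\psi\equiv_zu\qquad\text{and}\qquad|\psi|\lesssim\|u\|_{z,\lambda_k}.
\]
\end{lemma}

The next frequency can be added without creating an error, provided the banks are first shifted into phase.

\begin{lemma}\label{lem:tuning}
Let $S$ be tuned at level $k$, let $Q$ be a cell of level $k+1$, and put $\beta=\beta(Q)$. There is $s_Q\in\R^M$,
supported on the bank $\beta$, with $|s_Q|\le\lambda_{k+1}^{-1}$ and such that for all $z\in W_{k+1}(Q^3)$,
\[
\max_\xi\dist\big(\lambda_{k+1}(S(z)+s_Q)_{\beta,\xi},\Z\big)\le C_1\kappa,\qquad
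\sum_\xi\sin\big(2\pi\lambda_{k+1}(S+s_Q)_{\beta,\xi}\big)\,c_\xi(\lambda_{k+1}\,\cdot)\equiv_z0 .
\]
\end{lemma}

\section{Representation Results}\label{sec:main}

We regard a function on $\R^d$ as a function of the first $d$ coordinates of $\R^n$. To pass from one level to the
next, we apply the shifts of Lemma \ref{lem:tuning} to the banks of one parity. These shifts disturb the earlier
terms of $F$. By Lemma \ref{lem:control}, the banks of the other parity can cancel both this disturbance and the
previous error. All shifts are so small that Lemma \ref{lem:lookup} realizes them with small derivatives.

\begin{proposition}\label{prop:step}
Let $f\in C^R(\R^d)$ with $\|f\|_{C^R}\le1$. Suppose that $S$ is tuned at level $k$ and
\begin{equation}\label{eq:err}
\big\|F_k(\cdot,S(\cdot))-f\big\|_{W_k(x),\lambda_k}\le\lambda_{k+1}^{-1}\qquad\text{for all }x\in[0,1]^d .
\end{equation}
Then there are smooth $G_{k,L}\colon\R\to\R^M$, $L\in\Lambda$, with $|G_{k,L}|+|G_{k,L}'|\le2^{-k}$ such that
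\[
S^+(z)=S(z)+\sum_{L\in\Lambda}G_{k,L}(L\cdot z)
\]
is tuned at level $k+1$ and satisfies \eqref{eq:err} with $k+1$ in place of $k$.
\end{proposition}

Iterating the proposition gives the main result.

\begin{theorem}\label{thm:main}
For every $d\ge2$, there is a number $N(d)$ with the following property. Let $R=4(d+5)^2$ and let
$f\in C^R(\R^d)$ satisfy $\|f\|_{C^R}\le1$. Then there is a catalog network over $\FLip$ such that
\begin{enumerate}[\rm 1)]
\item its realization equals $f$ on $[0,1]^d$ and has the form \eqref{eq:rep},
\item it has width at most $N(d)$ and depth $4$, the last activation function being the identity,
\item the activation functions of its second and third layers are continuously differentiable, and
\item its affine maps and the activation functions of its first and third layers do not depend on $f$.
\end{enumerate}
\end{theorem}

Multiplying by a cutoff function and rescaling removes the normalization and replaces the cube by any compact
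set. So every real analytic function, including Ostrowski's, is a finite superposition of univariate Lipschitz
functions and addition on each compact subset of its domain. For $f$ of arbitrary norm, the constant $c$ in
\eqref{eq:rep} is rescaled accordingly.

\section{Consequences for Catalog Networks}\label{sec:cons}

Theorem \ref{thm:main} passes from the members of a catalog to all networks built from it. Thus adding smooth
multivariate functions to the Lipschitz catalog yields no new realizations on compact sets. The cost of removing
them does not depend on the input dimension of the network.

\begin{corollary}\label{cor:catalog}
Let $m\ge2$, and let $\mathcal F$ consist of $\FLip$ and all maps of class $C^{4(m+5)^2}$ in at most $m$ variables.
Consider a catalog network over $\mathcal F$ of depth $D$ and width $w$, and a compact set $X$ of inputs. Then there
is a catalog network over $\FLip$ of depth at most $4D$ and width at most $N(m)\,w$ with the same realization on $X$.
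\end{corollary}

The second consequence concerns spline networks of fixed shape as in \cite{KAN}. Refining their grids suffices
for convergence, with bounded slopes and without any compositional assumption on the target.

\begin{corollary}\label{cor:grid}
There is a number $K(d)$ such that, for $f$ as in Theorem \ref{thm:main} and $\varepsilon\in(0,1]$, the activation
functions in that theorem can be replaced by piecewise affine members of $\FLip$ with at most $K(d)/\varepsilon$
breakpoints in such a way that the realization differs from $f$ by at most $\varepsilon$ on $[0,1]^d$.
\end{corollary}

\section{Conclusion}\label{sec:concl}

Vitushkin's entropy bound rules out Lipschitz superpositions for general targets of low smoothness. We have shown
that no obstruction remains once the target is smooth enough, and that one architecture with three nonlinear
layers then represents all targets exactly. Several quantitative questions remain. The smallest sufficient order
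of smoothness lies between $d$ and $4(d+5)^2$, and we do not know its value. The width $N(d)$ produced by the proof
is far too large for numerical use. We also do not know whether two nonlinear layers, as in Kolmogorov's formula,
are enough.

\appendices

\section{Proofs for Section \ref{sec:prelim}}

\begin{IEEEproof}[\bf Proof of Lemma \ref{lem:waves}]
Let $J\psi$ be the jet of $\sum_\xi\psi_\xi c_\xi$ at $\theta_0$. The functions
$\prod_i\sin^{\alpha_i}(2\pi(\theta_i-\theta_{0,i}))$ with $|\alpha|<R$ are combinations of the $c_\xi$ with bounded
coefficients. Their jets at $\theta_0$ do not depend on $\theta_0$ and form a basis, since their leading terms are
$(2\pi)^{|\alpha|}(\theta-\theta_0)^\alpha$. So $J$ has a linear right inverse $J^+$ of norm at most $C$.

For 1), put $\tilde\varphi_\xi=\varphi_\xi-\varphi_\xi(\theta_0)$ and write the jet of
$\sum_\xi\sin(2\pi(\tilde\varphi_\xi+\tilde s_\xi))c_\xi$ as $2\pi J\tilde s+H(\tilde s)$. Then $|H(0)|\le C\kappa$,
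and the derivative of $H$ has norm at most $C(\kappa+|\tilde s|)$. Choose first $C_1$ large and then $\kappa$ small,
with $C_1\kappa\le1/2$. The map $\tilde s\mapsto-(2\pi)^{-1}J^+H(\tilde s)$ is then a contraction of the ball
$|\tilde s|\le C_1\kappa$ into itself. At its fixed point, the jet vanishes. Take
$s_\xi=\tilde s_\xi+m_\xi-\varphi_\xi(\theta_0)$, where $m_\xi$ is an integer nearest to $\varphi_\xi(\theta_0)$.

The map in 2) differs from $J$ by at most $CC_1\kappa$ in norm. After decreasing $\kappa$, a Neumann series gives the
right inverse.
\end{IEEEproof}

\section{Proofs for Section \ref{sec:inner}}

\begin{IEEEproof}[\bf Proof of Lemma \ref{lem:curves}]
We use induction on $k$ and include the following claim, which is trivial for $U_0$: between consecutive points of
$\delta_{k+1}\Z$, the curve $U_k$ is affine and has at most one nonconstant wire.

Every set $A(i')$ of level $k-1$ involves at most four labels. An interval of length $2\delta_k$ meets at most two
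intervals $I^3_{i'}$ of that level. So (L1) and (L2) exclude at most ten labels, and $\ell(i)$ exists.

For $i\in\Z$, let $w_i$ be the nonconstant wire of $U_{k-1}$ on $[i\delta,(i+1)\delta]$, if there is one. Rounding
preserves equality, so all other wires of $\bar U_k$ are constant on $[i\delta,(i+1)\delta+10\omega]$ with values in
$\omega\Z$. Now let $-1\le i<q$ and $k\ge2$. The intervals $I^3_{i'}$ of level $k-1$ cover $[-\delta_k,1]$ and have their
endpoints in $\delta_k\Z$, so one of them contains $[i\delta,(i+1)\delta]$. By 3) at level $k-1$, we have
$w_i\in A(i')$. Hence the label of $w_i$ is not $\ell(i)$, by (L2). This proves 2).

On $I_i^3$, the only pulses that can vary are those of $i\pm1$ and the last two of $i$. Together with the preceding
paragraph and (L1), this gives 3).

Each pause consists of ten intervals of length $\omega$. On each of them at most one pulse varies, and no pulse
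varies outside the pauses. With \eqref{eq:scales}, this proves the additional claim for $U_k$. All heights are at
most $\omega$, so the slopes in the pauses are at most $1$. Thus the Lipschitz constants $K_k$ of $U_k$ satisfy
\[
K_k\le\max\Big\{1,\frac{K_{k-1}+\delta_k}{1-10\delta_k}\Big\},
\]
and $K_k\le2$ for all $k$ if $q_1$ is large. Finally, pulses on the same wire do not overlap, so
$|U_k-U_{k-1}|\le2\delta+2\omega\le3\delta$.
\end{IEEEproof}

\begin{IEEEproof}[\bf Proof of Lemma \ref{lem:lookup}]
We omit the index $k$. Let $B=2^{d+2}dR^2$, which bounds the degree of $t^\mu$, and let $\Lambda=\{0,\dots,B\}^n$.
The \emph{address} of a cell $Q$ is
\[
a_Q=\sum_{j=1}^d(i_j+1)(2q)^{j-1}qh .
\]
Addresses are distinct multiples of $qh$ in $[0,\omega/2]$. So their distances modulo $\omega$ are at least
$qh>(2B+4)h$.

Fix an admissible $\mu$ and choose a cell $Q=(i_1,\dots,i_d)$ with $\mu_Q>0$. Call $(j,i)$ \emph{involved} if $i$ is
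the $j$th index of a cell in the support of $\mu$. For each $j$, there are one or two involved indices. If there are
two, they are consecutive and have different labels. Let $g=(g_1,\dots,g_r)$ list the coordinates
$z_{j,(\ell^j(i),s)}$ with $(j,i)$ involved and $s\in\{2,3\}$. Let $\bar g\in(\omega\Z)^r$ list the corresponding
constants in \eqref{eq:tQ}. Since $\sigma(u)$ is divisible by $u^R$,
\[
t^\mu=\sum_p e_p\Big(\frac{g-\bar g}{h}\Big)^p,\qquad\text{where }|e_p|\le C,\quad|p|\le B,\quad p_1,\dots,p_r\ge R .
\]
Fix a smooth $\chi$ that equals $1$ on $[-B-1,B+1]$ and vanishes outside $[-B-2,B+2]$. Let $H_p$ be the
$\omega$-periodization of
\[
u\mapsto\frac1{|p|!}\Big(\frac{u-a_Q}h\Big)^{|p|}\chi\Big(\frac{u-a_Q}h\Big).
\]
With $a(z)=\sum_jz_{j,(\ell^j(i_j),1)}$ and $\Delta_vH(u)=H(u+v)-H(u)$, define
\[
T_\mu(z)=\sum_pe_p\,\big(\Delta_{g_1}^{p_1}\cdots\Delta_{g_r}^{p_r}H_p\big)(a(z)).
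\]
Expanding the differences gives terms $H_p(a(z)+m\cdot g)$ with $0\le m\le p$. So $T_\mu$ has the required form and
satisfies 2). The resulting $G_{\mu,L}$ are supported within distance $(B+2)h$ of $a_Q+\omega\Z$. These sets are
disjoint for different $Q$, and each $Q$ is chosen for at most $C$ multi-indices. This gives 3).

For 1), let $x\in[0,1]^d$ and $z^*=W_k(x)$. We distinguish two cases.

Suppose first that some $g_l$ has a value $g_l^*\in\omega\Z$ at $z^*$. By periodicity, we may replace the step $g_l$ by
$g_l-g_l^*$. As $p_l\ge R$, we get $T_\mu=O(|g_l-g_l^*|^R)$ and hence $T_\mu\equiv_{z^*}0$. If $x\in X_\mu$, then
$0\le g_l^*-\bar g_l\le h<\omega$. So $g^*_l=\bar g_l$, and $t^\mu\equiv_{z^*}0$ as well.

Suppose now that no $g_l$ has a value in $\omega\Z$ at $z^*$. Let $(j,i)$ be involved. By Lemma \ref{lem:curves}.2, one of
the wires $(\ell^j(i),2)$ and $(\ell^j(i),3)$ carries a nonzero pulse at $x_j$. So $x_j\in I^1_{i'}$ for an index $i'$
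with $\ell^j(i')=\ell^j(i)$, and $i'$ is unique by (L1). Let $Q'=(i_1',\dots,i_d')$ be the cell obtained in this way from
$Q$. Applying Lemma \ref{lem:curves}.2 on the intervals $I_{i'}^0$, we see that at $z^*$ each $g_l$ lies in
$[0,h]+\omega\Z$ and $a(z^*)\in a_{Q'}+\omega\Z$. Thus all arguments of $H_p$ are within $Bh$ of $a_{Q'}+\omega\Z$.

If $Q'\ne Q$, then $T_\mu$ vanishes near $z^*$. Moreover, $x\notin Q^1$ by uniqueness, so $x\notin X_\mu$. If $Q'=Q$, then
for each involved $(j,i)$ both $i$ and $i'$ are within distance $1$ of $i_j$. Then $i'=i$ by (L1), so $x\in X_\mu$. In this
case the cutoff equals $1$ near all arguments. Subtracting the periods from $a$ and $g$ and using the identity
\[
\Delta_{v_1}^{p_1}\cdots\Delta_{v_r}^{p_r}\,\frac{u^{|p|}}{|p|!}=v_1^{p_1}\cdots v_r^{p_r},
\]
we obtain $T_\mu=t^\mu$ near $z^*$.
\end{IEEEproof}

\section{Proofs for Section \ref{sec:outer}}

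\begin{IEEEproof}[\bf Proof of Lemma \ref{lem:gates}]
Let $\tau=(\ell_j,A_j)_j$, assume that the jet is not zero, and fix $j$. The functions $g_A$ and $\sin^{2R}(\pi\,\cdot)$
have zero jets at the integers. So at $x_j$ the wires $(\ell_j,4)$ and $(\ell_j,5)$ of $U_k^j$ both lie outside
$\lambda_k^{-1}\Z\supseteq\omega_k\Z$. By Lemma \ref{lem:curves}.2, one of them carries a nonzero pulse. Hence
$x_j\in I_i^3$ for some $i$ with $\ell^j(i)=\ell_j$. On this interval both wires of $\bar U_k^j$ lie in $\omega_k\Z$, so the
fifth pulse of $i$ is nonzero at $x_j$. Therefore $x_j\in I_i^4$, and $\lambda_k$ times the value of the wire $(\ell_j,4)$
lies in $\nu(A^j(i))+\Z$. The jet of $g_{A_j}$ vanishes there unless $A_j=A^j(i)$. This proves the first assertion. The
second follows by inserting the heights of the last two pulses.
\end{IEEEproof}

\begin{IEEEproof}[\bf Proof of Lemma \ref{lem:control}]
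Write $\lambda=\lambda_k$, $\beta=\beta(Q)$ and $\varphi_\xi(\theta)=\lambda S_{\beta,\xi}(\theta/\lambda)$. By (T1) and (T3),
these functions satisfy the hypotheses of Lemma \ref{lem:waves}.2 at $\theta_0=\lambda z$. For $\psi$ with the stated
support, the $k$th summand of $F_k$ contributes to $\partial_yF_k(\cdot,S(\cdot))\psi$ the function
\[
2\pi\,2^{-k}\,\Gamma_{\tau(Q)}(\theta)\sum_\xi\psi_{\beta,\xi}\cos(2\pi\varphi_\xi(\theta))\,c_\xi(\theta),
\]
expressed in the rescaled variable $\theta$. By Lemma \ref{lem:gates}, $\Gamma_{\tau(Q)}(\theta_0)=1$. So multiplication by
$\Gamma_{\tau(Q)}$ is invertible on jets, with an inverse of norm at most $C$. Hence this contribution, viewed as a map from
$\psi_\beta$ to jets with the norm $\|\cdot\|_{z,\lambda}$, has a right inverse of norm at most $C2^k$.

The remaining contribution is $v=\partial_yF_{k-1}(\cdot,S(\cdot))\psi$, where $F_0=y_0$. Choose $\psi_0$ as the linear
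function of $\psi_\beta$ for which $v(z)=0$. Then $|\psi_0|\le C|\psi_\beta|$, and $v=0$ if $k=1$. For $k\ge2$ and
$1\le|\alpha|<R$, the chain rule, \eqref{eq:Fbound} and (T1) give
\[
|\partial^\alpha v|\le C\sum_{m=1}^{|\alpha|}\lambda_{k-1}^m\lambda^{|\alpha|-m}|\psi_\beta|
\le Cq_k^{-1}\lambda^{|\alpha|}|\psi_\beta| .
\]
Since $2^k/q_k$ is small, the sum of the two contributions still has a right inverse of norm at most $C2^k$.
\end{IEEEproof}

\begin{IEEEproof}[\bf Proof of Lemma \ref{lem:tuning}]
Write $\lambda=\lambda_{k+1}$. Split $z=(z',z'')$, where $z''$ consists of the coordinates $z_{j,w}$ with
$w\notin A^j(i_j)$, and split $\xi=(\xi',\xi'')$ in the same way. By (T2), $S_\beta$ depends only on $z''$. By Lemma
\ref{lem:curves}.3, $z''$ has a single value $z''_Q$ on $W_{k+1}(Q^3)$. For each fixed $\xi'$, apply Lemma
\ref{lem:waves}.1 at $\lambda z_Q''$ to the functions
$\varphi_{\xi''}(\theta'')=\lambda S_{\beta,(\xi',\xi'')}(\theta''/\lambda)$, which is allowed by (T1). Divide the resulting
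numbers by $\lambda$ to define $s_Q$. The sum in the statement equals
\[
\sum_{\xi'}c_{\xi'}(\lambda z')\sum_{\xi''}\sin\big(2\pi\lambda(S+s_Q)_{\beta,(\xi',\xi'')}\big)\,c_{\xi''}(\lambda z''),
\]
and each inner sum is a function of $z''$ with zero jet at $z''_Q$.
\end{IEEEproof}

\section{Proofs for Section \ref{sec:main}}

\begin{IEEEproof}[\bf Proof of Proposition \ref{prop:step}]
Abbreviate
\[
\lambda=\lambda_k,\qquad\rho=\lambda_{k+1}^{-1},\qquad\vartheta=(\lambda\rho)^{1/2^d}\le1,\qquad
e=F_k(\cdot,S(\cdot))-f .
\]
Cells and admissible multi-indices are of level $k+1$ unless stated otherwise. The chain rule, \eqref{eq:Fbound} and
(T1) show that on $\R^n$
\begin{equation}\label{eq:comp}
\big|\partial_z^\alpha\big[(\partial_y^\gamma F_k)(z,S(z)+y)\big]\big|\le C_\gamma\lambda^{|\alpha|+|\gamma|-1}
\qquad\text{for }y\in\R^M,\ |\alpha|\le R,\ |\alpha|+|\gamma|\ge1 .
\end{equation}
In particular, the derivatives of $e$ of order $R$ are bounded by $C\lambda^{R-1}$.

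\emph{Step 1: choice of the shifts.} We determine a vector $\psi_\mu\in\R^M$ for each admissible $\mu$. Introduce one real
variable $v_Q$ for each cell, and let
\[
E(z,v)=F_k\Big(z,S(z)+\sum_\mu\psi_\mu v^\mu\Big)-f(z)-e(z)\prod_Q(1-v_Q).
\]
Then $E(z,0)=0$. For admissible $\mu$, the coefficient of $v^\mu$ in the Taylor expansion of $E$ at $v=0$ is
\begin{equation}\label{eq:rmu}
r_\mu=\partial_yF_k\,\psi_\mu+\sum_{m=2}^{|\mu|}\frac1{m!}\sum_{\mu^1+\dots+\mu^m=\mu}
\partial_y^mF_k[\psi_{\mu^1},\dots,\psi_{\mu^m}]-\epsilon_\mu e .
\end{equation}
The derivatives of $F_k$ are evaluated at $(z,S(z))$. The $\mu^i$ are nonzero and therefore admissible. The number
$\epsilon_\mu$ equals $(-1)^{|\mu|}$ if all entries of $\mu$ are at most $1$, and it is $0$ otherwise.

For each $\mu$, pick $x_\mu\in X_\mu$ and a cell $Q_\mu$ \emph{of level $k$} with $x_\mu\in Q_\mu^5$. Put $z_\mu=W_k(x_\mu)$.
Let $s_\mu=s_Q$, as in Lemma \ref{lem:tuning}, if $v^\mu=v_Q$, and let $s_\mu=0$ if $|\mu|\ge2$. By induction on $|\mu|$, we
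choose $\psi_\mu$ such that $\psi_\mu-s_\mu$ is supported on the coordinate $0$ and the bank $\beta(Q_\mu)$, and
\begin{equation}\label{eq:psi}
r_\mu\equiv_{z_\mu}0,\qquad\lambda|\psi_\mu|\lesssim\min\{\lambda\rho,\vartheta^{|\mu|}\}.
\end{equation}
To see that this is possible, we estimate the terms of \eqref{eq:rmu} that do not contain $\psi_\mu-s_\mu$, in the norm
$\lambda\|\cdot\|_{z_\mu,\lambda}$. By \eqref{eq:comp}, a term with $m\ge2$ is at most $C\prod_i\lambda|\psi_{\mu^i}|$. By
induction, this is $\lesssim\min\{\lambda\rho,\vartheta^{|\mu|}\}$. The terms $\partial_yF_k\,s_\mu$ and $\epsilon_\mu e$ are at
most $C\lambda\rho$, by \eqref{eq:comp}, Lemma \ref{lem:tuning} and \eqref{eq:err}. They occur only for $|\mu|\le2^d$, in which
case $\lambda\rho\le\vartheta^{|\mu|}$. So Lemma \ref{lem:control} provides $\psi_\mu-s_\mu$. The induction has $2^dR$ steps,
and hence the accumulated constant is still of the form $C^k$.

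\emph{Step 2: the new map is tuned.} With the functions of Lemma \ref{lem:lookup} at level $k+1$, set
\[
G_{k,L}=\sum_\mu\psi_\mu G_{\mu,L},\qquad\text{so that}\qquad S^+=S+\sum_\mu\psi_\mu T_\mu .
\]
By \eqref{eq:psi} and Lemma \ref{lem:lookup}.3,
\[
|G_{k,L}^{(m)}|\lesssim\rho\,h_{k+1}^{-m}=q_{k+1}^{-m}\lambda_{k+1}^{m-1}\qquad\text{for }0\le m\le R .
\]
For large $q_1$, this yields $|G_{k,L}|+|G'_{k,L}|\le2^{-k}$ and
$|\partial^\alpha(S^+-S)|\le2^{-k-1}\kappa\lambda_{k+1}^{|\alpha|-1}$ for $1\le|\alpha|\le R$. So (T1) holds at level $k+1$.

The term $\psi_\mu T_\mu$ changes at most two banks. One is $\beta(Q_\mu)$. For a cell $(i_1,\dots,i_d)$ in the support of
$\mu$, the $j$th coordinate of $x_\mu$ lies both in $[i_j\delta_{k+1},(i_j+2)\delta_{k+1}]$ and in the $j$th factor of
$Q_\mu^3$. By (L2), no wire with label $\ell^j(i_j)$ belongs to the $j$th set in the type of $Q_\mu$. The other bank is
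$\beta(Q)$ in the case $v^\mu=v_Q$, and there Lemma \ref{lem:curves}.3 applies. In both cases, Lemma \ref{lem:lookup}.2 shows
that $T_\mu$ depends only on coordinates permitted for the bank. So (T2) is preserved.

Now fix $x\in[0,1]^d$, put $z^*=W_{k+1}(x)$, and let $\mathcal Q$ be the set of the at most $2^d$ cells with $x\in Q^1$. From
here on, we set $v_Q=0$ for $Q\notin\mathcal Q$ and write $t=(t_Q)_{Q\in\mathcal Q}$. Lemma \ref{lem:lookup}.1 gives
\begin{equation}\label{eq:local}
S^+\equiv_{z^*}S+\Psi(t),\qquad\text{where}\qquad\Psi(v)=\sum_{\operatorname{supp}\mu\subseteq\mathcal Q}\psi_\mu v^\mu .
\end{equation}
Suppose that $x\in Q^3$. The banks $\beta(Q_\mu)$ have the parity of $k$, and the cells in $\mathcal Q$ have distinct types.
So the only term of $\Psi$ in the bank $\beta(Q)$ is $s_Qv_Q$. Since $t_Q\equiv_{z^*}1$, we obtain
\begin{equation}\label{eq:bank}
S^+_{\beta(Q)}\equiv_{z^*}(S+s_Q)_{\beta(Q)} .
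\end{equation}
Together with Lemma \ref{lem:tuning}, this proves (T3).

\emph{Step 3: the new error.} The function $(F_{k+1}-F_k)(\cdot,S^+(\cdot))$ is a sum over $\tau$. If $x$ lies in no box
$Q^3$ of type $\tau$, the corresponding summand has zero jet at $z^*$ by Lemma \ref{lem:gates}. Otherwise it has zero jet by
\eqref{eq:bank} and Lemma \ref{lem:tuning}. Moreover, $x$ lies in some $Q^3$, so
$\prod_{Q\in\mathcal Q}(1-t_Q)\equiv_{z^*}0$. With \eqref{eq:local}, it follows that
\begin{equation}\label{eq:newerr}
F_{k+1}(\cdot,S^+(\cdot))-f\equiv_{z^*}E(\cdot,t(\cdot)).
\end{equation}
We claim that
\begin{equation}\label{eq:E}
|\partial_z^\alpha\partial_v^\gamma E(z^*,v)|\lesssim\lambda^{2|\alpha|-R-1}
\qquad\text{for }v\in[0,1]^{\mathcal Q},\ |\alpha|+|\gamma|<R .
\end{equation}
To prove this, write $E$ as its Taylor polynomial $\sum_\mu r_\mu v^\mu$ of degree $2^dR$ in $v$ plus a remainder. All $\mu$
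that occur are admissible, and $x\in X_\mu$.

For the polynomial, Lemma \ref{lem:curves}.1 gives $|z^*-z_\mu|\le7\delta_{k+1}=7\lambda^{-2}$. The jet of $r_\mu$ at $z_\mu$
vanishes. Its derivatives of order $R$ are $\lesssim\lambda^{R-1}$ by \eqref{eq:comp}, \eqref{eq:rmu} and \eqref{eq:psi}. So
Taylor's theorem gives
\[
|\partial^\alpha r_\mu(z^*)|\lesssim\lambda^{R-1}\lambda^{-2(R-|\alpha|)}=\lambda^{2|\alpha|-R-1}.
\]
For the remainder, it suffices to bound $\partial_z^\alpha\partial_v^{\gamma'}E$ on $[0,1]^{\mathcal Q}$ for
$|\gamma'|=2^dR+1$. Such a derivative annihilates the last two terms of $E$. By \eqref{eq:psi}, every derivative of
$\lambda\Psi$ of order $m$ is $\lesssim\vartheta^m$ on $[0,1]^{\mathcal Q}$. The chain rule and \eqref{eq:comp} therefore give
\[
|\partial_z^\alpha\partial_v^{\gamma'}E|\lesssim\lambda^{|\alpha|-1}\vartheta^{2^dR}
=\lambda^{|\alpha|-1}(\lambda\rho)^R\le\lambda^{|\alpha|-R-1}.
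\]
This proves \eqref{eq:E}.

Finally, $t(z^*)\in[0,1]^{\mathcal Q}$, and the derivatives of $t$ of order $m$ at $z^*$ are at most $Ch_{k+1}^{-m}$. Both
$h_{k+1}^{-1}$ and $\lambda^2$ are at most $\lambda_{k+1}$. Hence \eqref{eq:newerr}, \eqref{eq:E} and \eqref{eq:scales} imply
\[
\big\|F_{k+1}(\cdot,S^+(\cdot))-f\big\|_{z^*,\lambda_{k+1}}\le C^k\lambda^{-R-1}=\frac{C^k}{\lambda_k}\,\lambda_{k+2}^{-1}
\le\lambda_{k+2}^{-1}
\]
for large $q_1$. This is \eqref{eq:err} at level $k+1$.
\end{IEEEproof}

\begin{IEEEproof}[\bf Proof of Theorem \ref{thm:main}]
The map $S_1=0$ is tuned at level $1$, and $F_1(\cdot,0)=0$. So \eqref{eq:err} holds for $k=1$ and the target $f/\lambda_2$.
Proposition \ref{prop:step} gives maps
\[
S_k(z)=\sum_{L\in\Lambda}\sum_{l<k}G_{l,L}(L\cdot z)\qquad\text{with}\qquad
\big|F_k\big(W_k(x),S_k(W_k(x))\big)-f(x)/\lambda_2\big|\le\lambda_{k+1}^{-1}
\]
for all $x\in[0,1]^d$. The series $G_L=\sum_{l\ge1}G_{l,L}$ converges in $C^1$, and $|G_L|+|G_L'|\le1$. Thus $W_k$, $S_k$ and
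$F_k$ converge uniformly and have uniformly bounded Lipschitz constants. Passing to the limit, we get
\[
f(x)=\lambda_2\,F\Big(W(x),\sum_{L\in\Lambda}G_L(L\cdot W(x))\Big)\qquad\text{for }x\in[0,1]^d .
\]
By \eqref{eq:F}, this is \eqref{eq:rep} with $c=\lambda_2$.

The first layer of the network applies the components of the $U^j$ and passes on $x$ with identity functions. The second
applies the components of the $G_L$ and passes on $z$. The third applies the $\Phi_\eta$ and passes on $y_0$. The fourth forms
the sum. The identity and the components of $G_L$ belong to $\FLip$. The components of $U^j$ and the $\Phi_\eta$ do so after
division by constants, which we move into the affine maps. Since $q_1$ depends only on $d$, nothing except the $G_L$ depends
on $f$.
\end{IEEEproof}

\section{Proofs for Section \ref{sec:cons}}

\begin{IEEEproof}[\bf Proof of Corollary \ref{cor:catalog}]
Each $\mathcal G_l$ has at most $w$ scalar components, and their arguments range over compact sets as the input ranges over
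$X$. Regard a smooth component as a function of $m$ variables. After an affine change of variables, multiplication by a
cutoff function and division by a constant, Theorem \ref{thm:main} applies to it. A component in $\FLip$ is padded to depth $4$
with identity functions. Place these networks in parallel and merge $\mathcal A_l$ with their first affine maps. This replaces
$\mathcal G_l\circ\mathcal A_l$ by four layers of width at most $N(m)\,w$ without changing any value reached from $X$.
\end{IEEEproof}

\begin{IEEEproof}[\bf Proof of Corollary \ref{cor:grid}]
The affine maps depend only on $d$. So for inputs in $[0,1]^d$ and arbitrary activation functions in $\FLip$, all arguments
lie in an interval $[-K_0,K_0]$ with $K_0$ depending only on $d$. Given $\varepsilon'\in(0,1]$, interpolate each activation
function linearly at the points of $\varepsilon'\Z\cap[-K_0-1,K_0+1]$ and extend it by constants. The interpolant belongs to
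$\FLip$ and has error at most $\varepsilon'$ on $[-K_0,K_0]$. As in \cite{CJR}, each layer multiplies the previous error by at
most the norm of its matrix and adds at most $\varepsilon'$. The total error is therefore at most $K_1\varepsilon'$, where
$K_1\ge1$ depends only on $d$. Take $\varepsilon'=\varepsilon/K_1$.
\end{IEEEproof}

\end{document}
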